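\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\Ch}{\mathrm{Ch}}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\reg}{\mathrm{reg}}

\begin{document}

\title[A sharp topological Anderson transition]{A sharp topological Anderson transition in three-dimensional chiral systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For the Wilson-Dirac Hamiltonian on $\mathbb Z^3$ with weak independent disorder from the chiral symmetry class CI, the non-commutative odd Chern number is proved to jump at a single critical mass. On both sides of it, the zero-energy Green function decays exponentially, although the spectrum is the whole real line. The localization length diverges with the exponent $\nu=1$. At and near the critical point, the Green function scales to that of a free Dirac operator with renormalized velocity and mass. The disorder strength is fixed and all length scales are controlled. In particular, rare regions do not open a metallic phase between the two insulators.
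\end{abstract}

\maketitle

\section{Introduction}

A lattice Hamiltonian with chiral symmetry and its Fermi unitary are of the form
\begin{equation}\label{Ham}
H\;=\;\begin{pmatrix}0&A^*\\ A&0\end{pmatrix}\;,\qquad U_F\;=\;A\,|A|^{-1}\;.
\end{equation}
For a homogeneous random system on $\mathbb Z^3$, the topological phase is labelled by the non-commutative odd Chern number
$$
\Ch_3(U_F)\;=\;-\frac{\pi}{3}\sum_{\rho\in\mathcal S_3}(-1)^\rho\;\E\;\mathrm{tr}\,\langle 0|\prod_{j=1}^3\imath\,U_F^*[U_F,X_{\rho_j}]\,|0\rangle\;.
$$
Prodan and Schulz-Baldes \cite{PS} proved that this is an integer which cannot change while zero energy stays Anderson localized. Hence localization must fail somewhere between two distinct phases. Their index theorem leaves open whether it fails at one point or throughout an intermediate metallic phase, and how the localization length diverges. This paper answers both questions for the Dirac transition in class CI, the class of time-reversal invariant singlet superconductors \cite{SRL}, which is characterized by $A^T=A$.

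Identify $\mathbb R^4$ with the quaternions, let $J_1,J_2,J_3$ be the left multiplications by the imaginary units, and set $\gamma_j=\imath J_j$. These matrices are self-adjoint and antisymmetric, and form two copies of the Pauli matrices. On $\ell^2(\mathbb Z^3,\mathbb C^4)$ consider
\begin{equation}\label{Model}
A\;=\;D+m+\lambda V\;,\qquad D(p)\;=\;\sum_{j=1}^3\big(\imath\gamma_j\sin p_j+1-\cos p_j\big)\;.
\end{equation}
The Wilson-Dirac operator $D$ is given here by its symbol, and it satisfies $D^T=D$. The mass $m$ is real. The values $V_x$ of the potential are independent complex symmetric $4\times4$ matrices with a common density $e^{-\Phi}$, subject to two assumptions.

\begin{itemize}
\item[(D1)] $\Phi$ is $C^2$ with bounded second derivatives, and $\Phi(V)\geq c|V|^2-C$.
\item[(D2)] $\Phi$ is invariant under $V\mapsto\overline V$ and under $V\mapsto OVO^T$. Here $O$ is the right multiplication by an imaginary unit, or the left multiplication by a unit quaternion covering a rotation of the cube.
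\end{itemize}

The statistical symmetries (D2) leave the mass as the only relevant parameter. An example is a real Gaussian random mass, plus any non-zero multiple of an independent symmetric matrix with density proportional to $e^{-\mathrm{tr}\,V^*V}$. Since $V_x$ has full support, the spectrum of $H$ is almost surely $\mathbb R$, for all $m$ and $\lambda>0$. The localization length at zero energy is defined by
$$
\xi(m)\;=\;\inf\big\{\ell\geq1\;:\;\E\,|A^{-1}(x,0)|\leq e^{-|x|/\ell}\ \text{ for all }|x|\geq\ell\big\}\;.
$$

\begin{theorem}\label{Main}
Assume {\rm (D1)} and {\rm (D2)}. For every sufficiently small $\lambda>0$ there are numbers $m_c$, $v_*$, $Z$, which tend to $0$, $1$, $1$ as $\lambda\to0$, with the following properties. Write $\tau=|m-m_c|$.
\begin{enumerate}[\rm (i)]
\item If $|m|\leq\frac12$ and $m\neq m_c$, then there are $C,c>0$, locally uniform in $m$, such that
\begin{equation}\label{Loc}
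\E\,|(H-\imath\eta)^{-1}(x,y)|\;+\;\E\,|U_F(x,y)|\;\leq\;C\,e^{-c|x-y|}\;,\qquad\eta\in\mathbb R\;.
\end{equation}
Moreover, $\Ch_3(U_F)=0$ for $m>m_c$ and $|\Ch_3(U_F)|=2$ for $m<m_c$.

\item The localization length has the exponent $\nu=1$. More precisely, for small $\tau$,
$$
c\,\tau^{-1}\,|\log\tau|^{-1}\;\leq\;\xi(m)\;\leq\;C\,\tau^{-1}\,|\log\tau|^2\;.
$$

\item For $\chi,\varphi\in C_c^\infty(\mathbb R^3)$ and $m=m_c\pm\tau$ with $\tau\downarrow0$, one has in probability
$$
\tau^4\sum_{x,y}\chi(\tau x)\,A^{-1}(x,y)\,\varphi(\tau y)\;\longrightarrow\;\int_{\mathbb R^3}\chi\;(v_*\gamma\cdot\nabla\pm Z)^{-1}\varphi\;.
$$

\item At $m=m_c$, the function $\limsup_{\eta\to0}\E\,|(H-\imath\eta)^{-1}(x,0)|$ does not decay faster than every power of $|x|$. If $A_n$ is the operator at $m=m_c$ on a cube of side $n$ with antiperiodic boundary conditions, and $\chi,\varphi$ are smooth and antiperiodic with period $1$, then in probability
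$$
n^{-4}\sum_{x,y}\chi(x/n)\,A_n^{-1}(x,y)\,\varphi(y/n)\;\longrightarrow\;\int_{[0,1]^3}\chi\;(v_*\gamma\cdot\nabla)^{-1}\varphi\;.
$$
\end{enumerate}
\end{theorem}

Whether such a direct transition can exist has been debated in the physics literature. Fradkin \cite{Fra} found that weak disorder is perturbatively irrelevant at a three-dimensional Dirac point. Goswami and Chakravarty \cite{GC} predicted a direct transition with $\nu=1$ in all five topological classes, including CI, see also \cite{RAS}. On the other hand, Nandkishore, Huse and Sondhi \cite{NHS} argued that rare resonances destroy the Dirac point at any strength of potential disorder. This was contested in \cite{BDA}, but is supported by numerics in several symmetry classes \cite{PW}, and it has been argued to turn the direct transition of topological insulators into a metallic phase \cite{FWHP}. Theorem~\ref{Main} proves the prediction of \cite{GC} at zero energy in class CI, with all rare regions included. It does not contradict \cite{NHS,PW,FWHP}, which treat other classes.

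The role of the symmetry can be seen by counting. A resonance at distance $s$ from exact tuning acts as a point scatterer of strength $1/s$, and it affects Dirac waves of wavelength $L$ if $1/s\geq L^2$. If the detuning is a real number, the strongest scatterer in a volume $L^3$ has strength $L^3$. In \eqref{Model} the detuning is complex, and the strongest scatterer only has strength $L^{3/2}$.

The closest rigorous work is that of Antinucci, Fresta and Porta \cite{AFP}, who obtained the decay of the averaged Green function in a hierarchical approximation of a disordered semimetal. In one dimension, chiral transitions are governed by Lyapunov exponents \cite{MSH,MS}. In two dimensions, delocalization is known to occur somewhere between distinct phases \cite{GKS,PRR}, and disorder-induced phases have been obtained by homogenization away from the critical point \cite{Bal}. In three dimensions, a proof of absolutely continuous spectrum for the Anderson model has recently been announced \cite{OAI}, but it does not concern critical behavior. We know of no earlier determination of a localization length exponent at an Anderson transition of a genuinely three-dimensional lattice model with independent disorder.

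Two limitations should be stated. The theorem concerns the Fermi level $E=0$ only. Also, class AIII with no further symmetry remains open, because the a priori bound of Lemma~\ref{Apriori} uses $A^T=A$.

The proof is a renormalization of approximate solutions. At each scale, every smooth source is given an approximate solution whose coarse-grained value is close to that of a Dirac operator. Rare regions are not classified. They merely leave a residual, which is carried to larger scales until it can be removed. Several ingredients are borrowed. Renormalization of quenched disorder in the presence of rare regions goes back to \cite{BK}, infrared regulators of the kind used here appear in \cite{Wet}, and the treatment of isolated bad boxes is that of multiscale analysis \cite{FS,DK}. The dependence on $m$ is controlled by differentiating the measure, as in \cite{CCFS}, and the last step uses fractional moments \cite{AM,ASFH}.

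Section~\ref{Green} proves the a priori bounds and a localization criterion. Section~\ref{Effective} introduces the approximate solutions and the running mass and velocity. Section~\ref{Step} carries out one renormalization step, and Section~\ref{Critical} constructs the critical mass. Section~\ref{Final} completes the proof of Theorem~\ref{Main}.

\section{Green functions of chiral systems in class CI}\label{Green}

\subsection{Conventions}

On $\mathbb Z^3$, $|x|$ is the maximum norm and $B(y,r)$ the closed ball. Matrices carry the operator norm. Functions on $\mathbb Z^3$ take values in the $4\times4$ matrices, and $\delta_y$ equals the identity at $y$ and $0$ elsewhere. The pairing $(\phi,\psi)=\sum_x\phi(x)^T\psi(x)$ obeys $|(\phi,\psi)|\leq\|\phi\|_1\|\psi\|_\infty$ and $(A\phi,\psi)=(\phi,A\psi)$. Momenta lie in $[-\pi,\pi]^3$. For real $\mu$, the matrix $D(p)+\mu$ is a multiple of a unitary. With $a_j=1-\cos p_j$ and $|\mu|\leq\frac12$,
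\begin{equation}\label{Gap}
|D(p)+\mu|^2\;=\;\mu^2+2(1+\mu)\sum_ja_j+2\sum_{i<j}a_ia_j\;\geq\;\mu^2+c|p|^2\;.
\end{equation}

The basic random variable is $\omega_x=m+\lambda V_x$, so that $m$ enters only through the law. If $Y$ is a polynomially bounded function of $\omega$ in a finite set $B$, then
\begin{equation}\label{Score}
\partial_m\,\E\,Y\;=\;\E\,(Y\,\Sigma_B)\;,\qquad\Sigma_B\;=\;\lambda^{-1}\sum_{x\in B}(\partial_{\bf 1}\Phi)(V_x)\;,
\end{equation}
where $\partial_{\bf 1}$ is the derivative along the identity matrix. By (D1), the summands are centered and sub-Gaussian. Also by (D1), the conditional density of a diagonal entry of $V_x$, given the other entries, is bounded by a constant. Indeed, Taylor's formula in that entry gives $\int e^{-\Phi(z+h)}d^2h\geq c\,e^{-\Phi(z)}$.

\subsection{An a priori bound}

The following is a chiral counterpart of the one-site and two-site averaging bounds of \cite{AM,Min}.

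\begin{lemma}\label{Apriori}
Let $\Lambda$ be finite, let $A$ be the sum of $\omega$ and any deterministic symmetric matrix on $\ell^2(\Lambda,\mathbb C^4)$, and define $H$ by \eqref{Ham}. Then, for $\eta\in\mathbb R$, $0<q<2$ and $t>0$,
\begin{align}
\E\big(|(H-\imath\eta)^{-1}(x,y)|^q\;\big|\;\omega_z,\ z\neq x,y\big)&\;\leq\;C_q\,\lambda^{-q}\;,\label{Ap1}\\
\PP\big(\max_{x,y}|A^{-1}(x,y)|>t\big)&\;\leq\;C|\Lambda|(\lambda t)^{-2}+C|\Lambda|^2(\lambda t)^{-3.9}\;.\label{Ap2}
\end{align}
\end{lemma}

\proof Let $i,j$ label the standard basis. Exchanging the block rows of $H-\imath\eta$ and using $A^*=\overline A$ gives a symmetric matrix $M$ with $2\times2$ blocks
$$
M_{ij}\;=\;\begin{pmatrix}A_{ij}&-\imath\eta\,\delta_{ij}\\-\imath\eta\,\delta_{ij}&\overline{A_{ij}}\end{pmatrix}\;.
$$
These belong to the skew field of matrices $\left(\begin{smallmatrix}\alpha&\beta\\-\bar\beta&\bar\alpha\end{smallmatrix}\right)$, on which the norm is multiplicative and at least $|\alpha|$. Let $G=M^{-1}$, and let $G^{(i)}$ be the inverse after deleting the index $i$. These inverses exist almost surely. By Schur's formula, the entry $\alpha$ of $G_{ii}^{-1}$ is $\lambda V_{ii}$ plus a term independent of $V_{ii}$. Therefore $|G_{ii}|>t$ has probability at most $C(\lambda t)^{-2}$, conditionally on all other entries, and the same holds for $G^{(i)}_{jj}$. Schur's formula also gives $G_{ji}G_{ii}^{-1}G_{ij}=G_{jj}-G^{(i)}_{jj}$ for $i\neq j$. Since $G_{ji}=G_{ij}^T$,
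$$
|G_{ij}|^2\;\leq\;|G_{ii}|\,|G_{jj}|+|G_{ii}|\,|G^{(i)}_{jj}|\;.
$$
Now \eqref{Ap1} follows from the Cauchy-Schwarz inequality. Averaging first over $V_{ii}$ and then over $V_{jj}$ shows $\E(|G_{ii}||G^{(i)}_{jj}|)^{1.95}\leq C\lambda^{-3.9}$. A union bound over the diagonal entries and over these products gives \eqref{Ap2}. \qed

\medskip

For $\eta\neq0$, the averaged bound \eqref{Ap1} passes to infinite volume. Multiplying by $|\eta|^q$ and letting $\eta\to0$ shows that $0$ is almost surely not an eigenvalue of $H$. Thus $U_F$ is unitary for every $m$.

\subsection{A finite-volume criterion}

Let $G^\eta_\Lambda=(H_\Lambda-\imath\eta)^{-1}$, where $H_\Lambda$ is the restriction to $\Lambda$. Fix $s=1/100$. For an integer $\ell\geq3$ and a constant $C_1$ determined below, set
$$
\vartheta_\ell(m,\eta)\;=\;C_1\,\lambda^{-2s}\,\ell^6\,\max_{|u|=\ell}\E\,|G^\eta_{B(0,\ell)}(0,u)|^s\;.
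$$

\begin{lemma}\label{Criterion}
If $\vartheta=\vartheta_\ell(m,\eta)\leq\frac12$, then
\begin{equation}\label{Decay}
\E\,|(H-\imath\eta)^{-1}(y,x)|\;\leq\;C\lambda^{-1}\,\vartheta^{\frac13\lfloor|x-y|/2\ell\rfloor}\;.
\end{equation}
If $\vartheta_\ell(m_0,0)<\frac12$ for some $\ell$, then \eqref{Loc} holds, and $\xi$ is bounded, in a neighborhood of $m_0$.
\end{lemma}

\proof We follow \cite{ASFH}. Let $B=B(y,\ell)$, $B^+=B(y,\ell+1)$, let $\Lambda\supset B(y,\ell+2)$ be finite, and let $x\in\Lambda\setminus B^+$. Two resolvent identities give
$$
|G_\Lambda(y,x)|\;\leq\;C\sum|G_B(y,u)|\,|G_\Lambda(u',z)|\,|G_{\Lambda\setminus B^+}(z',x)|\;,
$$
with $(u,u')$ and $(z,z')$ running over the bonds leaving $B$ and $B^+$. The outer factors are independent of each other and of $\omega_{u'},\omega_z$. Hence the middle factor can be averaged out by \eqref{Ap1}. Next,
$$
|G_{\Lambda\setminus B^+}(z',x)|\;\leq\;|G_\Lambda(z',x)|+C\sum|G_{\Lambda\setminus B^+}(z',w')|\,|G_\Lambda(w,x)|\;,
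$$
with $(w,w')$ running over the bonds leaving $B^+$. Average the $s$-th power of each product over $V_{z'},V_{w'}$, using the Cauchy-Schwarz inequality and \eqref{Ap1}.

In these at most $40$ real variables, an entry of $G_\Lambda(w,x)$ is a quotient $P/Q$ of polynomials of degree at most $16$. For such polynomials, $\E|P|^t$ is comparable to $\|P\|^t$ for $0<t\leq1$ and any fixed norm. Moreover $\E|Q|^{-4s}\leq C\|Q\|^{-4s}$, by (D1) and the Gaussian small-ball bound $\PP(|Q|\leq t\|Q\|)\leq Ct^{1/16}$ of \cite{CW}. H\"older's inequality then yields $(\E|P/Q|^{2s})^{1/2}\leq C\,\E|P/Q|^s$. Altogether, for suitable $C_1$,
$$
\E\,|G_\Lambda(y,x)|^s\;\leq\;\vartheta\max_{|z-y|\leq\ell+2}\E\,|G_\Lambda(z,x)|^s\;.
$$
Iterate this and interpolate with \eqref{Ap1} for $q=\frac32$. The result is \eqref{Decay} for $G_\Lambda$, with $|x-y|$ replaced by $\min\{|x-y|,\mathrm{dist}(y,\Lambda^c)\}$. By the resolvent identity, $G_{B(0,n)}(y,x)$ therefore converges in probability. The limit satisfies \eqref{Decay} and is an inverse kernel for $H-\imath\eta$, also for $\eta=0$.

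The function $\vartheta_\ell$ is continuous in $(m,\eta)$, because \eqref{Ap1} gives uniform integrability. This proves uniform decay for $m$ near $m_0$ and small $|\eta|$. For the other $\eta$, use the Combes-Thomas bound $C|\eta|^{-1}(1+c|\eta|)^{-|x-y|}$. The bound on $U_F$ follows from $\mathrm{sgn}\,H=\frac1\pi\int(H-\imath\eta)^{-1}d\eta$. \qed

\begin{lemma}\label{Amplify}
There is a constant $C_2$ such that the following holds for large $L$ and integers $a\geq1$ with $a,\lambda^{-1}\leq L^6$. Suppose that, with probability at least $1-L^{-1/4}$, each $x\in B(0,a)$ has a function $g$ supported in $B(x,a)$ with $\|Ag-\delta_x\|_1\leq1/L$. Then $\vartheta_{C_2a}(m,0)\leq L^{-30}$.
\end{lemma}

\proof Fix an integer $n$ and put $\ell=60n^2a$, $B=B(0,\ell)$. Say that $x$ fails if it has no such $g$. By independence, $B$ contains $n$ failing sites at mutual distances larger than $8a$ with probability at most $C_nL^{-n/4}$. Otherwise the failing sites are covered by fewer than $n$ balls of radius $8a$. Then, for one of the radii $t=20naj$ with $1\leq j\leq2n$, no site with $||x|-t|<10na$ fails.

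Let $h=A_B^{-1}\delta_u$ with $|u|=\ell$. In that shell, $0=(g,Ah)=(Ag,h)$ gives $|h(x)|\leq L^{-1}\max_{B(x,2a)}|h|$. After $n$ iterations, $|h|\leq L^{-n}\|h\|_\infty$ on the sphere $|x|=t+1$. The resolvent identity expresses $h(0)$ through these values and $A_{B(0,t)}^{-1}$. By \eqref{Ap1}, therefore,
$$
\vartheta_\ell(m,0)\;\leq\;C_n\,(\ell/\lambda)^{C}\,\big(L^{-ns}+L^{-n/8}\big)\;,
$$
with an exponent $C$ independent of $n$. Choose $n$ large. \qed

\section{The effective Dirac operator on a given scale}\label{Effective}

\subsection{Scales and regulators}

Set $L_0=\lceil\lambda^{-1/5}\rceil$ and $L_{k+1}=\lceil L_k^{1.001}\rceil$. At level $k$ the index is usually dropped, and a prime refers to level $k+1$. We write
$$
r\;=\;L\log^2L\;,\qquad\varepsilon\;=\;\lambda^{1/2}L^{-3/10}\;.
$$
Note that $\lambda\geq L^{-5}$. From now on $\lambda$ is small, so that every $L$ is large, and constants do not depend on $k,m,\lambda$. The notation $a\lesssim a'$, or $a=\widetilde O(a')$, means $|a|\leq C(\log L)^Ca'$. A quantity is \emph{negligible} if it is $O(L^{-n})$ for all $n$. An event is \emph{overwhelming} if its complement has negligible probability.

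Let $S_k$ be the average over a cube of side $L_k$, composed with its adjoint. Its symbol $\prod_j\big(\sin(L_kp_j/2)/(L_k\sin(p_j/2))\big)^2$ is non-negative and has mean $L_k^{-3}$. Define
$$
\Pi\;=\;S_0S_1\cdots S_k\;,\qquad R\;=\;L^{-1}\Pi^2\;.
$$
The kernel of $\Pi$ is a symmetric probability distribution of range at most $2L$. For a real mass and velocity $\theta=(\mu,v)$, put $\|\theta\|_k=L|\mu|+|v|$ and
$$
\Gamma\;=\;(vD+\mu+R)^{-1}\;,\qquad K_\theta\;=\;L^{-1}\,\Pi\,\Gamma\,\Pi\;.
$$
Call $\theta$ \emph{admissible} if $\|\theta-(0,1)\|_k\leq c_0$, with $c_0$ a small constant.

\begin{lemma}\label{Free}
For admissible $\theta$ and $|q|\leq c_0/L$, one has $|\Gamma(p+\imath q)|\leq C/(|p|+L^{-1})$. The kernels of $K_\theta$, of $L^{-1}\Gamma\Pi$, and of the first two $\theta$-derivatives of $K_\theta$ w.r.t.\ $\|\cdot\|_k$ are bounded by $CL^{-3}e^{-c|x-y|/L}$.
\end{lemma}

\proof One has $|vD+R|^2\geq v^2|D|^2+R^2$, and $R(p)\geq1/(4L)$ for $|p|\leq c/L$. The mass and the imaginary shift change the symbol by $O(c_0/L)$. This gives the first claim. The symbol $\Pi(p+\imath q)$ is bounded, and its $L^1$-norm is at most $CL^{-3}$, by Plancherel's theorem for the two factors of $S_k$. A contour shift gives the kernel bounds. \qed

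\subsection{Approximate solutions}

Fix an admissible $\theta$. For the source $f_y=L^2\Pi\delta_y$, the free solution $\Gamma f_y$ is of order one, and its coarse-grained value is $L^3K_\theta\delta_y$. For a trial function $\psi$, define the residual and the deviation
$$
\rho_y(\psi)\;=\;(A+R)\psi-f_y\;,\qquad w_y(\psi)\;=\;\Pi\psi-L^3K_\theta\delta_y\;.
$$

\begin{definition}
The \emph{cost} of a site $y$ is
$$
X_y\;=\;\min\big\{\|\rho_y(\psi)\|_1+L^{-5/3}\|\psi\|_\infty\;:\;\mathrm{supp}\,\psi\subset B(y,r),\ \|w_y(\psi)\|_\infty\leq\varepsilon\big\}\;.
$$
The site is \emph{regular} if $X_y\leq\lambda^{1/4}L^{0.015}$ and some $\psi$ supported in $B(y,3r)$ satisfies
\begin{equation}\label{Reg}
\|\rho_y(\psi)\|_1\leq L^{-90}\;,\qquad\|w_y(\psi)\|_\infty\leq2\varepsilon\;,\qquad\|\psi\|_\infty\leq L^{5/3}X_y\;.
\end{equation}
It is \emph{local} if some $g_y$ supported in $B(y,r)$ satisfies
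$$
\|(A+R)g_y-\delta_y\|_1\leq L^{-100}\;,\qquad\|g_y\|_\infty\leq L^{5/3}\;.
$$
It is \emph{good} if it is regular and local. For regular $y$, let $\psi_y$ be the unique element of least Hilbert-Schmidt norm in the convex set \eqref{Reg}. Otherwise let $\psi_y$ be a minimizer for $X_y$.
\end{definition}

These notions depend only on $\theta$ and on $\omega$ in $B(y,3r)$, and not on $m$. The free solution, truncated to $B(y,r)$, is always a competitor. Hence
\begin{equation}\label{Crude}
X_y\;\leq\;CL^4\big(1+\max\nolimits_{B(y,r)}|\omega|\big)\;.
\end{equation}

\begin{lemma}\label{Repair}
\begin{enumerate}[\rm (i)]
\item If all sites of $B(y,2r)$ are local and $X_x\leq\lambda^{1/4}L^{0.015}$ on $B(y,4r)$, then $y$ is regular.
\item Let $y$ be regular. Suppose each $x\in B(y,4r)$ has a function $\phi_x$ supported in $B(x,r)$ with $\|\rho_x(\phi_x)\|_1\leq L^{-70}$ and $\|\phi_x\|_\infty\leq L^2$. Then $\|\Pi\psi_y-\Pi\phi_y\|_\infty\leq4L^{-70}$.
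\end{enumerate}
\end{lemma}

\proof For finitely supported $\phi_x$ and $\zeta$, the symmetry of $A+R$ gives
\begin{equation}\label{Recip}
L^2(\Pi\zeta)(x)\;=\;(f_x,\zeta)\;=\;(\phi_x,(A+R)\zeta)-(\rho_x(\phi_x),\zeta)\;.
\end{equation}
With $\zeta=\psi_y-\phi_y$, this proves (ii). For (i), let $\phi_x$ be minimizers for $X_x$, and put $\zeta=\sum_zg_z\,\rho_y(\phi_y)(z)$. Then $\psi=\phi_y-\zeta$ satisfies the first and third bounds in \eqref{Reg}. By \eqref{Recip}, $|\Pi\zeta(x)|\leq3L^{-1/3}X_xX_y\leq\varepsilon$, which gives the second. \qed

\medskip

Set $\pi_k=\min\{\varepsilon,L^4\lambda^{900}\}$ and $P=10^6$. The induction hypothesis $\mathcal H_k(m,\theta)$ is that
$$
(\E\,X_0^P)^{1/P}\;\leq\;\lambda^{1/4}L^{0.01}\;,\qquad\PP\big(\text{some site of }B(0,r)\text{ is not local}\big)\;\leq\;\pi_k\;.
$$
By Markov's inequality, $X_0>\lambda^{1/4}L^{0.015}$ then has probability at most $L^{-5000}$. Since $\pi_k\geq L^{-4500}$, Lemma~\ref{Repair}(i) shows that $\mathcal H_k(m,\theta)$ implies
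\begin{equation}\label{Good}
\PP\big(\text{some site of }B(0,r)\text{ is not good}\big)\;\leq\;C\pi_k\;\leq\;C\varepsilon\;.
\end{equation}

\subsection{The running mass and velocity}

Let $\Psi$ and $\mathcal R$ be the operators with columns $L^{-3}\psi_y$ and $L^{-3}\rho_y(\psi_y)$. Let $K^\circ_\theta$ be $K_\theta$ truncated to range $4r$, which is a negligible change. Then
\begin{equation}\label{Columns}
(A+R)\Psi\;=\;L^{-1}\Pi+\mathcal R\;,\qquad\Pi\Psi\;=\;K_\theta^\circ+W\;.
\end{equation}
The second equation defines $W$. For \emph{every} $\omega$, it has range $4r$ and entries bounded by $2\varepsilon L^{-3}$. Let $W^\reg$ be $W$ with the columns of the irregular sites replaced by $0$. Its mean $\overline W=\E\,W^\reg$ is a convolution.

The definition of $W^\reg$ is covariant under the symmetries in (D2), provided that left multiplications are combined with the corresponding lattice rotations, and complex conjugation with $x\mapsto-x$. The last symmetry makes $\overline W(p)$ a real matrix. It commutes with the right multiplications, so it is a left multiplication by a quaternion. Cubic covariance then forces
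\begin{equation}\label{Taylor}
\overline W(p)\;=\;\alpha_0+\alpha_1\,\imath\gamma\cdot p+O(|p|^2)\;,\qquad\alpha_0,\alpha_1\in\mathbb R\;.
\end{equation}
For any convolution $Q$, extract such coefficients by
$$
\alpha_0=\tfrac14\,\mathrm{Re\,tr}\,Q(0)\;,\qquad\alpha_1=\tfrac1{12}\sum_j\mathrm{Re\,tr}\big(-\imath\gamma_j\,\partial_jQ(0)\big)\;.
$$
The differential $dK_\theta[\dot\mu,\dot v]=-L^{-1}\Pi^2\Gamma^2(\dot\mu+\dot vD)$ is also of the form \eqref{Taylor}. With $\kappa=(1+L\mu)^{-1}$, its coefficients are
\begin{equation}\label{Coeff}
\alpha_0=-\kappa^2L\dot\mu\;,\qquad\alpha_1=-\kappa^2L\dot v+2\kappa^3vL^2\dot\mu\;.
\end{equation}
Hence there is a unique $\mathcal J_\theta Q\in\mathbb R^2$ such that $dK_\theta[\mathcal J_\theta Q]$ and $Q$ have the same coefficients. If $Q$ has range $4r$, then
\begin{equation}\label{Jet}
\|\mathcal J_\theta Q\|_k\;\lesssim\;L^3\sup\nolimits_x|Q(x,0)|\;.
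\end{equation}
The \emph{running parameters} are
$$
\Theta_k(m,\theta)\;=\;\theta+\mathcal J_\theta\overline W\;.
$$
By \eqref{Score} and \eqref{Jet}, they are $C^1$ in $m$ and
\begin{equation}\label{Run}
\|\Theta_k-\theta\|_k\;\lesssim\;\varepsilon\;,\qquad\|\partial_m\Theta_k\|_k\;\lesssim\;\varepsilon\,L^{3/2}/\lambda\;.
\end{equation}

\section{Implementing the renormalization step}\label{Step}

\subsection{Lowering the regulator}

We replace $R$ by a regulator $\widetilde R$ belonging to a length $\widetilde L=bL$, where $\frac12L^{0.001}\leq b\leq L^{0.003}$. Three situations are needed:
\begin{enumerate}[(a)]
\item $\widetilde R=R'$ and $\widetilde L=L'$, with $\theta$ admissible at level $k+1$;
\item $\widetilde R=0$ and $\widetilde L=1/|\mu|$;
\item $\widetilde R=0$ and $\mu=0$, with $\omega$ periodic and all operators acting on antiperiodic functions of period $\widetilde L$.
\end{enumerate}
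In each case $R-\widetilde R=L^{-1}\Pi\Delta\Pi$, with $\Delta=1-S'^2/b$ in (a) and $\Delta=1$ otherwise. Put $\tilde r=\widetilde L\log^2\widetilde L$, $\widetilde\Gamma=(vD+\mu+\widetilde R)^{-1}$ and
$$
N\;=\;(1-\Delta K_\theta)^{-1}\;=\;\widetilde\Gamma\,\Gamma^{-1}\;=\;1+L^{-1}\Delta\Pi\widetilde\Gamma\Pi\;.
$$
In (a) and (b), Lemma~\ref{Free} and \eqref{Gap} give $|\widetilde\Gamma(p+\imath q)|\leq C\widetilde L$ for $|q|\leq c/\widetilde L$. Thus the kernel of $N-1$, weighted by $e^{c|x|/\widetilde L}$, has $\ell^2$-norm at most $CbL^{-3/2}$. It follows that $N$ has norm at most $Cb^3$ on $\ell^\infty$, and that its truncation $N^\circ$ to range $10^{-6}\tilde r$ differs from it negligibly. In (c), all momenta satisfy $|p|\geq\pi/\widetilde L$. The same norm bound follows, and we take $N^\circ=N$.

On $\ell^\infty$ one has $\|N^\circ\Delta W\|\lesssim b^3\varepsilon\leq L^{-0.29}$. Define
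$$
\mathcal C\;=\;\sum_{j=0}^{999}(N^\circ\Delta W)^jN^\circ\;.
$$
This operator has range at most $\tilde r/200$.

\begin{lemma}\label{Lower}
For every $\omega$ and every bounded $h$, one has in the supremum norm
\begin{align}
(A+\widetilde R)\Psi\mathcal Ch&\;=\;L^{-1}\Pi h+\mathcal R\mathcal Ch+O(L^{-250}\|h\|_\infty)\;,\label{Low1}\\
\Pi\Psi\mathcal Ch&\;=\;L^{-1}\Pi\widetilde\Gamma\Pi h+N^\circ WN^\circ h+\widetilde O(b^9\varepsilon^2\|h\|_\infty)\;.\label{Low2}
\end{align}
In {\rm (a)} and {\rm (b)}, if all sites of $B(x,\tilde r/100)$ are good, then there is $\tilde g_x$ supported in that ball with
\begin{equation}\label{Low3}
\|(A+\widetilde R)\tilde g_x-\delta_x\|_1\;\leq\;L^{-80}\;,\qquad\|\tilde g_x\|_\infty\;\leq\;2L^{5/3}\;.
\end{equation}
\end{lemma}

\proof By \eqref{Columns}, $(A+\widetilde R)\Psi=L^{-1}\Pi(1-\Delta K^\circ_\theta-\Delta W)+\mathcal R$. Since $\mathcal C$ is a truncated Neumann series for the inverse of the bracket, \eqref{Low1} follows. To get \eqref{Low2}, expand $(K_\theta^\circ+W)\mathcal C$ to first order in $W$, and use $K_\theta N=L^{-1}\Pi\widetilde\Gamma\Pi$ and $1+K_\theta N\Delta=N$.

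For the last claim put $h=\Delta\Pi g_x$ and $\tilde g_x=g_x+\Psi\mathcal Ch$. Regular sites obey $\|\psi_z\|_\infty\leq L^{5/3+0.015}$. Hence \eqref{Recip}, with $\phi_z=\psi_z$ and $\zeta=g_x$, gives $\|h\|_\infty\leq CL^{-1/3+0.015}$. Consequently $\|\Psi\mathcal Ch\|_\infty\lesssim b^3L^{4/3+0.03}$, which proves the second bound. Finally $(A+\widetilde R)g_x=(A+R)g_x-L^{-1}\Pi h$, and $\|\mathcal R\mathcal Ch\|_1\lesssim b^6L^{-90}$. So the first bound follows from \eqref{Low1}. \qed

\subsection{The induction step}

\begin{proposition}\label{Induction}
Suppose that $\|\theta-(0,1)\|_{k+1}\leq c_0/2$, that $\mathcal H_k(m,\theta)$ holds, and that
\begin{equation}\label{Tol}
\|\theta'-\Theta_k(m,\theta)\|_{k+1}\;\leq\;\lambda^{1/2}L'^{-1/3}\;.
\end{equation}
Then $\mathcal H_{k+1}(m,\theta')$ holds. Moreover, with $\theta$ and $\theta'$ held fixed in the derivative,
\begin{align}
\|\Theta_{k+1}(m,\theta')-\Theta_k(m,\theta)\|_{k+1}&\;\leq\;\lambda\,L^{-0.55}\;,\label{Inc}\\
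\|\partial_m\Theta_{k+1}(m,\theta')-\partial_m\Theta_k(m,\theta)\|_{k+1}&\;\leq\;L^{0.95}\;.\label{IncDer}
\end{align}
\end{proposition}

\proof We are in situation (a), with $b\leq2L^{0.001}$. Write $\Theta=\Theta_k(m,\theta)$. By \eqref{Run} and \eqref{Tol}, both $\|\Theta-\theta\|_{k+1}$ and $\|\theta'-\theta\|_{k+1}$ are $\widetilde O(b\varepsilon)$.

\smallskip
\emph{Step 1: new trial functions.} Put $h_y=LL'^2S'\delta_y$ and $\phi_y=\Psi\mathcal Ch_y$. Then $L^{-1}\Pi h_y=f'_y$, $\|h_y\|_\infty\leq1$, and $\phi_y$ is supported in $B(y,r')$. Let $F=N^\circ S'/b$. Since $|N(p)|\leq Cb$ and the symbol of $S'$ has mean $L'^{-3}$, the entries of $F$ are $O(L'^{-3})$. As $N^\circ h_y=L'^3F\delta_y$, we get $\|\mathcal Ch_y\|_\infty\leq C$. Applying $S'$ to \eqref{Low2} gives
\begin{equation}\label{Response}
\Pi'\phi_y\;=\;L'^3\big(K'_\theta+b\,FWF\big)\delta_y+\widetilde O(b^9\varepsilon^2)\;.
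\end{equation}

\smallskip
\emph{Step 2: the deviation contracts.} Take $y=0$. One column of $W$ contributes $\widetilde O(b\varepsilon L'^{-3})$ to $bL'^3(FWF)(x,0)$. Split the columns in $B(0,r')$ into residue classes modulo $\lceil7r\rceil$. There are $\widetilde O(L^3)$ classes, with $\widetilde O(b^3)$ members each. Within a class, the events of regularity and the columns of $W^\reg$ are independent.

By \eqref{Good}, a class has more than $\log L$ irregular members with probability at most $(b^4\varepsilon)^{\log L}$. So it is overwhelming that
\begin{equation}\label{Few}
\#\{z\in B(0,r')\;:\;z\text{ irregular}\}\;\lesssim\;L^3\;.
\end{equation}
The irregular columns then contribute $\widetilde O(\varepsilon b^{-2})$. By Hoeffding's inequality in each class, it is also overwhelming that $W^\reg-\overline W$ contributes, for all $x$,
$$
\widetilde O\big(L^3\cdot b^{3/2}\cdot b\varepsilon L'^{-3}\big)\;=\;\widetilde O(\varepsilon b^{-1/2})\;.
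$$

For the mean, write $\overline W=dK_\theta[\Theta-\theta]+Q$. By \eqref{Taylor} and the definition of $\Theta$, the symbol of $Q$ and its gradient vanish at $0$. Thus $|Q(p)|\lesssim\varepsilon\min\{1,L^2|p|^2\}$. Since $|N(p)|\leq C(|p|+L^{-1})/(|p|+L'^{-1})$, this gives $|NQN|\lesssim\varepsilon$. Hence $Q$ contributes $\widetilde O(\varepsilon/b)$. The other part is transported exactly:
\begin{equation}\label{Transport}
b^{-1}S'N\;dK_\theta[\,\cdot\,]\;NS'\;=\;dK'_\theta[\,\cdot\,]\;.
\end{equation}
By Lemma~\ref{Free}, the entries of $L'^3(K'_\theta+dK'_\theta[\Theta-\theta]-K'_{\theta'})$ are $\widetilde O(b^2\varepsilon^2+\lambda^{1/2}L'^{-1/3})$. Altogether it is overwhelming that
$$
\|\Pi'\phi_0-L'^3K'_{\theta'}\delta_0\|_\infty\;\lesssim\;\varepsilon b^{-1/2}+b^9\varepsilon^2+\lambda^{1/2}L'^{-1/3}\;.
$$
The left side is therefore at most $\varepsilon'=\varepsilon b^{-3/10}$, and $\phi_0$ is a competitor for $X'_0$.

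\smallskip
\emph{Step 3: the cost.} Regular columns have residual at most $L^{-90}$, and irregular ones at most $X_z$. All columns obey $\|\psi_z\|_\infty\leq L^{5/3}X_z$. Hence \eqref{Low1}, \eqref{Few} and $\|\mathcal Ch_0\|_\infty\leq C$ give, on an overwhelming event,
$$
X_0'\;\lesssim\;\max_{z\in B(0,r')}X_z+L^{-80}\;.
$$
Using \eqref{Crude} on the complement, $(\E X_0'^P)^{1/P}\lesssim L'^{3/P}\lambda^{1/4}L^{0.01}$. Since $3/P=3\cdot10^{-6}$ and $b^{0.01}\geq L^{10^{-5}}$, the first half of $\mathcal H_{k+1}$ follows.

\smallskip
\emph{Step 4: locality.} Let $B=B(0,2r')$. Suppose first that $\pi_{k+1}=L'^4\lambda^{900}$. By \eqref{Good}, all sites of $B$ are good except with probability $\widetilde O(b^3L^4\lambda^{900})$, which is at most $\pi_{k+1}$. In that case put $e_y=(A+R')\tilde g_y-\delta_y$. The function $\tilde g_y-\sum_x\tilde g_x\,e_y(x)$ is bounded by $3L^{5/3}$ and has error at most $L^{-160}$. So every $y\in B(0,r')$ is local at level $k+1$.

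Otherwise $\pi_{k+1}=\varepsilon'$, and this forces $L'\geq\lambda^{-200}$. Let $G$ be the inverse of the restriction of $A+R'$ to $B$. By \eqref{Ap2},
$$
\PP\big(\max|G(x,y)|>L'^{5/3}\big)\;\lesssim\;\lambda^{-4}L'^{-1/3}\;.
$$
By \eqref{Good} and independence, $B$ contains two sites which are not good and more than $20r$ apart with probability $\widetilde O(b^6\varepsilon^2)$. Both probabilities are below $\varepsilon'/2$. Assume that neither event occurs, and let $y\in B(0,r')$.

For $t=r'/4$ or $t=3r'/4$, all sites with $||x-y|-t|\leq r'/10$ are good. There, $u=G\delta_y$ solves $(A+R')u=0$. Pairing with $\tilde g_x$ gives $|u(x)|\leq L^{-80}\max_{B(x,r'/50)}|u|$ whenever $||x-y|-t|\leq r'/20$. Two applications show $|u(x)|\leq L^{-158}$ for $||x-y|-t|\leq r'/50$. Truncating $u$ to $B(y,t)$ produces an error which involves only these values and the bounded operator $D+R'$. Its $\ell^1$-norm is below $L'^{-100}$. Thus $y$ is local at level $k+1$, and $\mathcal H_{k+1}(m,\theta')$ is proved.

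\smallskip
\emph{Step 5: the running parameters.} Consider
$$
Y(x)\;=\;L'^3\big(W'^\reg+K'^\circ_{\theta'}-K'^\circ_\theta-b\,FW^\reg F\big)(x,0)\;.
$$
This is a function of $\omega$ in $B(0,4r')$ which does not involve $m$, and it is always $\widetilde O(b\varepsilon)$. Suppose that $0$ is regular at level $k+1$ and that all of $B(0,6r')$ is regular at level $k$. By \eqref{Good} at both levels, this fails with probability $\widetilde O(b^3\varepsilon)$. When it holds, Lemma~\ref{Repair}(ii) applies at level $k+1$ to the functions $\phi_x$ of Step 1, and \eqref{Response} shows $Y=\widetilde O(b^9\varepsilon^2)$. Furthermore, it is overwhelming that $\Sigma_{B(0,4r')}=\widetilde O(L'^{3/2}/\lambda)$. By \eqref{Score},
\begin{equation}\label{Ybound}
|\E\,Y|\;\lesssim\;b^9\varepsilon^2\;,\qquad|\partial_m\E\,Y|\;\lesssim\;b^9\varepsilon^2L'^{3/2}/\lambda\;.
\end{equation}
Applying the linear map $\mathcal J'_{\theta'}$ to the definition of $Y$ yields
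$$
\Theta_{k+1}-\theta'\;=\;\mathcal J'_{\theta'}(L'^{-3}\E\,Y)+\mathcal J'_{\theta'}(K'^\circ_\theta-K'^\circ_{\theta'})+\mathcal J'_{\theta'}(bF\overline WF)\;.
$$
The second term does not depend on $m$, and equals $\theta-\theta'+\widetilde O(b^2\varepsilon^2)$. The third involves only the first-order Taylor polynomial of $\overline W$. By \eqref{Taylor}, \eqref{Transport} and \eqref{Coeff}, it equals $(1+T)(\Theta-\theta)$, where the linear map $T$ does not depend on $m$ and has norm $\widetilde O(b\varepsilon)$ w.r.t.\ $\|\cdot\|_{k+1}$. Now \eqref{Jet}, \eqref{Run} and \eqref{Ybound} bound the left sides of \eqref{Inc} and \eqref{IncDer} by $\widetilde O(b^9\lambda L^{-0.6})$ and $\widetilde O(b^{11}L^{0.9})$. \qed

\section{The critical mass}\label{Critical}

Put $t_k=\frac14\lambda^{1/2}L_k^{-4/3}$, $I_0=[-t_0,t_0]$ and $\theta_0=(0,1)$.

\begin{lemma}\label{Start}
For $m\in I_0$, the hypothesis $\mathcal H_0(m,\theta_0)$ holds and $\|\partial_m\Theta_0(m,\theta_0)-(1,0)\|_0\leq1$. Moreover, $\|\Theta_0(0,\theta_0)-\theta_0\|_0\leq\lambda^{1/2}L_0^{-1/2}$.
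\end{lemma}

\proof Here $\lambda$ is comparable to $L^{-5}$, and it is overwhelming that $|\omega|\leq2t_0$ on $B(0,10r)$. Let $\Gamma^\circ$ be $\Gamma$ truncated to range $r/100$. By Lemma~\ref{Free} and Plancherel's theorem, its kernel is bounded in $\ell^2$. On $\ell^\infty$, therefore, $\|\Gamma^\circ\omega\|\lesssim L^{3/2}t_0$, which is below $L^{-2}$. For $f=\delta_y$ or $f=f_y$, the function
$$
u\;=\;\sum_{j=0}^{59}(-\Gamma^\circ\omega)^j\,\Gamma^\circ f
$$
is supported in $B(y,r)$, is bounded by $C$, and has $\|(A+R)u-f\|_1\leq L^{-100}$. Since $\|\Pi\Gamma^\circ\|\leq CL$, its deviation for $f=f_y$ is at most $CLt_0\leq\varepsilon$. It is thus overwhelming that all $y\in B(0,5r)$ are local, with $X_y\leq CL^{-5/3}\leq\frac12\lambda^{1/4}$. Together with \eqref{Crude}, this proves $\mathcal H_0$.

By Lemma~\ref{Repair} and \eqref{Score}, $L^3\overline W\delta_0$ equals $\E\,\Pi u-L^3K^\circ_{\theta_0}\delta_0$ up to $O(L^{-60})$, where $f=f_0$, and the same holds for the $m$-derivatives. Now $u$ is a polynomial in $\omega=m+\lambda V$, which can be differentiated directly. The term $j=1$ contributes $(1,0)$ to $\partial_m\Theta_0$, up to a negligible error. The terms $j\geq2$ contribute $\widetilde O(L^{5/2}t_0)=o(1)$ in the norm $\|\cdot\|_0$. At $m=0$, the terms $j\geq1$ contribute $\widetilde O(\lambda L)$ to $\Theta_0-\theta_0$, and this is below $\lambda^{1/2}L^{-1/2}$. \qed

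\begin{proposition}\label{Flow}
There are $m_c\in I_0$, $v_*$ and $Z$, tending to $0$, $1$, $1$ as $\lambda\to0$, such that:
\begin{enumerate}[\rm (i)]
\item For all $k$, $\mathcal H_k(m_c,(0,v_k))$ holds with admissible $(0,v_k)$, and $v_k\to v_*$.
\item Let $m\in I_0$, $\tau=|m-m_c|>0$, and let $l$ be the last level with $L_l^{1.001}\leq1/\tau$. Then $\mathcal H_l(m,(\mu,v))$ holds for an admissible pair with $\frac12\leq\mu/(m-m_c)\leq2$. As $m\to m_c$, one has $\mu/(m-m_c)\to Z$ and $v\to v_*$.
\end{enumerate}
\end{proposition}

\proof (i) We construct nested intervals $I_k=[m_k-t_k,m_k+t_k]$ and parameters $\theta_k=(0,v_k)$. Write $\Theta_k(m,\theta_k)=(\bar\mu_k(m),\bar v_k(m))$. The requirements are that $\mathcal H_k(m,\theta_k)$ holds on $I_k$, that $\|\Theta_k(m_k,\theta_k)-\theta_k\|_k\leq\lambda^{1/2}L_k^{-1/2}$, and that on $I_k$
$$
|\partial_m\bar\mu_k-1|\;\leq\;L_0^{-1}+\sum_{j<k}L_j^{-0.05}\;,\qquad|\partial_m\bar v_k|\;\leq\;L_k^{0.96}\;.
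$$
Lemma~\ref{Start} provides this for $k=0$, with $m_0=0$.

Given level $k$, the function $\bar\mu_k$ has a zero $m_{k+1}$ with $|m_{k+1}-m_k|\leq2\lambda^{1/2}L_k^{-3/2}$. In particular $I_{k+1}\subset I_k$. Set $v_{k+1}=\bar v_k(m_{k+1})$, so that $|v_{k+1}-v_k|\leq L_k^{-1/2}$. On $I_{k+1}$,
$$
\|\Theta_k(m,\theta_k)-\theta_{k+1}\|_{k+1}\;\leq\;(2L_{k+1}+L_k^{0.96})\,t_{k+1}\;\leq\;\lambda^{1/2}L_{k+1}^{-1/3}\;.
$$
Proposition~\ref{Induction} now gives all requirements at level $k+1$. Define $m_c=\lim m_k$, $v_*=\lim v_k$ and $Z=\lim\partial_m\bar\mu_k(m_c)$. The last limit exists by \eqref{IncDer}.

(ii) For $j\leq k$, \eqref{IncDer} gives $|\partial_m\bar\mu_k-\partial_m\bar\mu_j|\leq2L_j^{-0.05}$ on $I_k$. Each $\partial_m\bar\mu_j$ is continuous, so $\sup_{I_k}|\partial_m\bar\mu_k-Z|\to0$. Let $k$ be determined by $m\in I_k\setminus I_{k+1}$. Since $|m_{k+1}-m_c|\leq CL_{k+1}^{-1/6}t_{k+1}$, we have $t_{k+1}/2\leq\tau\leq2t_k$, and hence $l\geq k+1$. As $m\to m_c$,
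$$
\bar\mu_k(m)\;=\;(Z+o(1))(m-m_c)\;,\qquad\bar v_k(m)\;=\;v_*+o(1)\;.
$$
From level $k$ on, redefine the parameters by $\theta_{j+1}=\Theta_j(m,\theta_j)$ for $k\leq j<l$. Then \eqref{Tol} is trivial. By \eqref{Inc}, the masses in $\theta_{k+1},\ldots,\theta_l$ stay within $2\lambda L_k^{-1.55}=o(\tau)$ of $\bar\mu_k(m)$, and the velocities stay within $L_k^{-1/2}$ of $\bar v_k(m)$. For small $\lambda$, all these errors are small uniformly in $k$. So the masses are at most $2\tau\leq2L_l^{-1.001}$ in modulus. Therefore Proposition~\ref{Induction} applies at each of these steps, and $\theta_l$ has the stated properties. \qed

\section{Localization, scaling limits and the odd Chern number}\label{Final}

This section proves Theorem~\ref{Main}.

\subsection{Localization away from the critical mass}

Let $m\in I_0$ and $m\neq m_c$. At the level $l$ of Proposition~\ref{Flow}(ii) we are in situation (b). By \eqref{Good}, all sites of $B(0,2\tilde r)$ are good, except with probability $\widetilde O(b^3\varepsilon)$, which is below $L^{-1/4}$. By \eqref{Low3}, Lemma~\ref{Amplify} applies with $a=\lceil\tilde r\rceil$. Lemma~\ref{Criterion} then gives \eqref{Loc}. Since $\vartheta\leq L^{-30}$ and $\lambda^{-1}\leq L^5$, \eqref{Decay} also gives
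$$
\xi(m)\;\leq\;2C_2a\;\leq\;C\tau^{-1}|\log\tau|^2\;.
$$

If $t_0\leq|m|\leq\frac12$, take $L=L_0$ and $a=\lceil1/\lambda\rceil$. It is overwhelming that $|\lambda V|\leq|m|/2$ on $B(0,2a)$. Replace $V$ by $0$ outside this ball. By \eqref{Gap} and the Combes-Thomas estimate, the inverse of the resulting operator has a kernel bounded by $C|m|^{-1}e^{-c|m||x-y|}$. Since $|m|a\geq\lambda^{-1/5}$, its truncated columns satisfy the hypothesis of Lemma~\ref{Amplify}. Again \eqref{Loc} follows.

\subsection{The scaling limits}

For (iii), remain in situation (b), on the event that $B(0,2\tilde r)$ is good. Its probability tends to $1$ as $\tau\to0$. Write $\varphi_\tau(x)=\varphi(\tau x)$ and
$$
h_\varphi\;=\;\sum_{j<10^5}(1-\Pi)^j\varphi_\tau\;.
$$
Since $\tau L\leq L^{-0.001}$, this function is bounded, is supported in $B(0,C/\tau)$, and satisfies $\Pi h_\varphi=\varphi_\tau+O(L^{-100})$. Put $\psi=L\Psi\mathcal Ch_\varphi$. Then $\|\psi\|_\infty\leq L^3$. By \eqref{Low1}, $A\psi-\varphi_\tau$ is $O(L^{-80})$ and supported in $B(0,\tilde r)$. As $\E|A^{-1}(x,y)|\leq C/\lambda$, the difference $(\chi_\tau,A^{-1}\varphi_\tau)-(\chi_\tau,\psi)$ tends to $0$ in probability. By \eqref{Low2},
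$$
\tau^4(\chi_\tau,\psi)\;=\;\tau^4(h_\chi,\Pi\psi)+o(1)\;=\;\tau^4\big(\chi_\tau,(vD+\mu)^{-1}\varphi_\tau\big)+\widetilde O(\tau Lb^9\varepsilon)+o(1)\;.
$$
The errors tend to $0$. Since $v\to v_*$ and $\mu/\tau\to\pm Z$, the main term converges to the stated limit, by Fourier transformation and \eqref{Gap}.

For the limit in (iv), take $\tau=1/n$, the last level $l$ with $L_l^{1.001}\leq n$, and $\theta=(0,v_l)$. Repeat the sample $\omega$ periodically. This is situation (c). Since $r/n\to0$, \eqref{Good} still holds, and all sites are good with probability tending to $1$. The matrix $A_n$ is symmetric, so \eqref{Ap1} applies to it. The computation above, with pairings summed over one period, gives the claim.

\subsection{Divergence of the localization length}

Choose $\chi$ and $\varphi$ with supports at distance at least $1$, such that the limits in (iii) do not vanish. The sum in (iii) has $O(\tau^{-6})$ terms. For small $\tau$, there is therefore a site with $|x|\geq1/\tau$ and $\E|A^{-1}(x,0)|\geq c\tau^2$. If $\xi<1/\tau$, this implies $e^{-1/(\tau\xi)}\geq c\tau^2$. The lower bound in (ii) follows.

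Suppose that the function in (iv) decayed faster than every power. The resolvent identity bounds $|G^\eta_{B(0,\ell)}(0,u)|$, for $|u|=\ell$, by $O(\ell^2)$ terms. Each is an infinite-volume Green function at distance at least $\ell$, times at most one entry of $G^\eta_{B(0,\ell)}$. By \eqref{Ap1} and the Cauchy-Schwarz inequality, letting $\eta\to0$ would give $\vartheta_\ell(m_c,0)<\frac12$ for large $\ell$. By Lemma~\ref{Criterion}, $\xi$ would be bounded near $m_c$, contradicting (ii).

\subsection{The values of the invariant}

We use \cite[Theorem 5.1]{PS}. It states that $\Ch_3$ is integer-valued and continuous on covariant unitaries, w.r.t.\ the norm
$$
\|U\|'\;=\;\sum_x(1+|x|)^4\big(\E\,|U(x,0)|^4\big)^{1/4}\;,
$$
whenever this norm is finite. The compact configuration space required there is obtained by compactifying the single-site space. For fixed $V$, the operator $U_F$ is strongly continuous in $m$ wherever $0$ is not an eigenvalue. By \eqref{Loc} and dominated convergence, it is continuous in $\|\cdot\|'$ for $m\neq m_c$. Hence $\Ch_3$ is constant on each side of $m_c$, and it remains to compute it at $m=\pm\frac12$.

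Let $H^0$ and $U^0$ denote the operators with $\lambda=0$ at these masses. We claim that $\|U_F-U^0\|'\to0$ as $\lambda\to0$. Take $\ell=\lceil\log^2\lambda\rceil$. Except with probability $e^{-c/\lambda^2}$, one has $|\lambda V|\leq\frac14$ on $B(0,\ell)$, and then $H$ agrees on this ball with an operator having the gap $(-\frac14,\frac14)$. The Combes-Thomas estimate, the resolvent identity and \eqref{Ap1} give $\vartheta_\ell(\pm\frac12,\eta)\leq\frac12$ for all $\eta$. As in Lemma~\ref{Criterion},
\begin{equation}\label{Far}
\E\,|U_F(x,0)|\;\leq\;C\lambda^{-1}e^{-c|x|/\ell}\;.
\end{equation}

On the other hand, $\big((H-\imath\eta)^{-1}-(H^0-\imath\eta)^{-1}\big)\delta_0$ has norm at most $C\lambda|\eta|^{-1}(1+|\eta|)^{-1}$ in $L^2(\PP;\ell^2)$. Insert this for $|\eta|\geq\lambda$ into the integral for $\mathrm{sgn}\,H$. The part $|\eta|<\lambda$ is $O(\lambda)$, because $|\arctan(\lambda/E)|\leq C\lambda/|E-\imath\lambda|$ and $(H-\imath\lambda)^{-1}\delta_0$ is bounded in the same norm. Thus
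$$
\E\,|(U_F-U^0)(x,0)|^2\;\leq\;C\lambda^2\log^2\lambda\;.
$$
Use this for $|x|\leq\ell^2$. For $|x|>\ell^2$, use \eqref{Far} and the exponential decay of $U^0$. The claim follows, and so $\Ch_3(U_F)=\Ch_3(U^0)$ for small $\lambda$.

Finally, $U^0$ consists of two copies of the map $\mathbb T^3\to S^3=\mathrm{SU}(2)$ obtained by normalizing $(m+\sum_j(1-\cos p_j),\sin p_1,\sin p_2,\sin p_3)$. The point $(-1,0,0,0)$ has no preimage for $m=\frac12$, and the single regular preimage $p=0$ for $m=-\frac12$. Hence $|\Ch_3(U^0)|$ equals $0$ and $2$, respectively. This completes the proof of Theorem~\ref{Main}. \qed

\end{document}
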